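# Near-Logarithmic Approximation Hardness and Improved Algorithms for Scheduling with Communication Delays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study precedence-constrained scheduling with a uniform communication delay [SICOMP'90]. There are $n$ jobs and $m$ identical machines. A job must wait for its predecessors, and it must wait $c$ further time units for each predecessor that ran on another machine. The goal is to minimize the makespan. Schuurman and Woeginger asked in 1999, in their list of ten open problems in scheduling, whether a constant-factor approximation exists. We prove that none exists unless P = NP.

More precisely, for every sufficiently large constant $c$, approximation within a factor of $\log c/(36\log\log c)$ is NP-hard, even with unit jobs and unlimited machines. The previous lower bound in this setting was $1+1/(c+4)$.

We then give an $O(\min\{\log^2 c,\log^{3/2}n\})$-approximation algorithm for arbitrary job lengths and any number of machines. The previous ratio was $O(\log c\log m)$. Together, the results show that the best ratio for a fixed delay $c$ is $(\log c)^{\Theta(1)}$ unless P = NP.

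## 1 Introduction

Precedence-constrained scheduling is the basic model for executing a parallel computation. In its plain form, list scheduling is a 2-approximation [12]. The problem becomes harder when jobs need something besides machine time. If they share a resource budget, the best known ratio is $O(\log n)$ [3]. Das and Sun [6] recently ruled out a constant ratio for that problem. Their lower bound is $\Omega((\log t_{\max})^\alpha)$ for some $\alpha>0$, where $t_{\max}$ is the maximum job length.

The other classical requirement is communication: a job that reads data produced on another machine has to wait for it [21, 22]. Here too the best known ratio is polylogarithmic [8], but only constant lower bounds were known. Whether a constant ratio is possible is part of Open Problem 3 of Schuurman and Woeginger [23]. Bansal [4] highlighted the question again in 2017.

**This paper.** We answer the question negatively, with a lower bound that is nearly logarithmic in the delay. We also give an algorithm whose ratio is polynomially related to this bound.

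**Problem definition.** The input consists of a directed acyclic graph (DAG) $D=(V,E)$ on $n$ jobs, a positive integer length $t_v$ for each job, a number $m$ of identical machines, and an integer delay $c\ge2$.

A ***feasible schedule*** gives each job one machine and a start time $S(v)\ge0$. Jobs run without preemption or duplication, and jobs on the same machine do not overlap. Each edge $(u,v)$ must satisfy

$$S(v)\ \ge\ \begin{cases}S(u)+t_u&\text{if $u$ and $v$ use the same machine,}\\ S(u)+t_u+c&\text{otherwise.}\end{cases}$$

These conditions then also hold whenever $D$ has a path from $u$ to $v$. We write OPT for the minimum makespan. In the standard notation the problem is $P\mid \mathrm{prec},c\mid C_{\max}$. The case of unit jobs and unlimited machines (equivalently, $m=n$) is $P\infty\mid \mathrm{prec},p_j=1,c\mid C_{\max}$. Logarithms are to base 2, and $[h]=\{1,\dots,h\}$.

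**Our contribution.**

- **(Hardness.) [Section 3]** Our main result holds for the most restricted version of the problem.

  **Theorem 1.1.** *For every sufficiently large fixed $c$, it is NP-hard to approximate the minimum makespan within a factor of $\dfrac{\log c}{36\log\log c}$, even with unit jobs and unlimited machines.*

- **(Algorithms.) [Section 4]** Our upper bound holds for the general version.

  **Theorem 1.2.** *There is an $O(\min\{\log^2c,\log^{3/2}n\})$-approximation algorithm for $P\mid\mathrm{prec},c\mid C_{\max}$ with expected polynomial running time. For fixed $c$, the ratio $O(\log^2 c)$ is achieved in deterministic polynomial time.*

*The lower bound rests on a gadget that we call a **fence** [Section 2]. For a topological reason, a single fence forces many communication delays. The reduction makes it hard to decide whether successive fences can incur these delays at the same time.*

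**Summary of our results.**

| | Previous | This paper |
|---|---|---|
| Hardness, unit jobs and unlimited machines | $1+1/(c+4)$ [11] | $\Omega(\log c/\log\log c)$ |
| Ratio in terms of the delay | $O(c)$ [12], $O(\log c\log m)$ [8] | $O(\log^2c)$ |
| Ratio in terms of the number of jobs | $O(\log^2n)$ [8] | $O(\log^{3/2}n)$ |

### 1.1 Technical Overview

**Schedules as phases.** Up to constant factors, a schedule of unit jobs is a division of the DAG into consecutive phases. Every connected piece of a phase must have at most $c$ jobs, and we want few phases.

**A new toolbox: fences.** Take a long path whose edges alternate in direction. Its depth is one, but it is too large for a single phase. The product of $h$ such paths needs $h+1$ phases, by the argument showing that $h$-dimensional Hex cannot end in a draw. Conversely, $h+1$ phases suffice, and we have much freedom in choosing them. We may cut each path anywhere, provided the cuts are frequent.

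**Hardness of approximation.** We arrange many fences in $h$ rounds. Each job is labeled by a table with $h$ rows, whose entries are hypergraph vertices or stars. A job precedes a job of the next round if the second label arises from the first by adding stars.

Suppose the hypergraphs have nearly balanced 2-colorings. Let each row take a threshold vote on the colors of its entries. Adding stars can only raise a vote, and a few stars do not stop the vote from flipping frequently along a path. The votes therefore cut every fence, consistently across all rounds. The rounds overlap, and $2h$ phases suffice.

Suppose instead that every large vertex set contains many hyperedges. A Ramsey argument then finds hyperedges whose vertices the schedule treats alike. One late job in a fence now delays an entire fence of the next round, at the price of one more star per row. The rounds cannot overlap, and more than $h^2$ phases are needed. The construction works when $c\ge h^{O(h)}$.

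**Designing the algorithms.** The first algorithm splits the DAG into slabs in which every job has few ancestors and descendants. It then orders the jobs of a slab by how many of their ancestors lie in a random sample. The second algorithm solves a semidefinite relaxation and adds up $O(\log n)$ perturbed copies of the fractional start times.

### 1.2 Related Work

**Uniform delays.** The model is due to Rayward-Smith [22] and Papadimitriou and Yannakakis [21]. For unit jobs and unlimited machines, the known hardness factors were $7/6$ for $c=1$ [15] and $1+1/(c+4)$ for $c\ge 2$ [11]. A factor of 2 was claimed without proof in [21]; see [8, 23]. With limited machines, the problem without delays is already hard within $2-\epsilon$ under a variant of the Unique Games Conjecture [24].

Davies et al. [8] obtained the ratio $O(\log c\log m)$ by clustering a metric derived from a linear program. Our phases are their length-$c$ intervals, and our relaxation is a semidefinite version of their metric constraints. Maiti et al. [18] gave a polylogarithmic approximation that extends to related machines.

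If jobs may be duplicated, there is a 2-approximation for unlimited machines [21]. For unit jobs on limited machines, there is an asymptotic $O(\log c/\log\log c)$-approximation [17]. Our slabs use the ancestor counting of these two papers.

**Non-uniform delays.** Super-constant hardness is known when each edge has its own delay. Davies et al. [7] proved it for general lengths, and Guruswami, Ren and Tang [14] proved it for unit jobs. These reductions pin jobs to machines using very large delays on some edges and zero delay on others, so they do not apply to a uniform delay.

The work [14] is the closest to ours. It also starts from the hypergraph coloring theorem of Guruswami and Lee [13], and it also accumulates a loss over successive layers.

**Tools.** Fences play the role that the chains of Das and Sun [6] play in resource scheduling. Both are gadgets whose costs are shared in one case and add up in the other. The proof of Property 2.3 adapts Gale's proof of the Hex theorem [10]. Lemma 3.2 uses the averaging argument behind Erdős's box theorem [9].

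## 2 Fences—a New Toolbox for Communication Delay Lower Bounds

**Phases and clusters.** The ***weight*** of a job is $w_v=\min\{t_v,c\}$. A ***phase map*** is a function $\phi:V\to\mathbb Z$ with $\phi(u)\le\phi(v)$ for every edge $(u,v)$.

Keep only the edges whose ends have the same phase, and ignore their directions. The resulting connected components are the ***clusters*** of $\phi$.

A ***$(K,s)$-phasing*** is a phase map that takes at most $K$ values and whose clusters have weight at most $s$. By renumbering, we always assume that its values lie in $\{0,\dots,K-1\}$.

**Property 2.1.** *(a) A schedule of makespan at most $Kc$ yields a $(K,2c)$-phasing. (b) For unit jobs and unlimited machines, a $(K,c)$-phasing yields a schedule of makespan at most $(2K-1)c$.*

*Proof.* (a) Put $\phi(v)=\lfloor S(v)/c\rfloor$. The ends of an edge within a phase start less than $c$ apart, so they use the same machine. Hence a cluster runs on one machine, and its jobs start within one window of length $c$. All but the last of them have total length less than $c$. The last has weight at most $c$.

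(b) Give each cluster its own machine. Run the clusters of phase $i$ during $[2ic,(2i+1)c]$, each in topological order. ∎

**Property 2.2.** *A sum of phase maps is a phase map. Each summand is constant on every cluster of the sum.*

*Proof.* No summand decreases along an edge. If the sum is unchanged along an edge, so is every summand. ∎

**What is a fence?** For positions $p,q\in\{0,\dots,2c\}$, write $p\preceq q$ if $p=q$, or if $p$ is even and $|p-q|=1$. This is the zigzag order

$$0\to1\leftarrow2\to3\leftarrow\cdots\leftarrow 2c.$$

The ***fence*** $F_h$ has one unit job for each $y\in\{0,\dots,2c\}^h$. It has an edge $(y,y')$ whenever $y\ne y'$ and $y_k\preceq y'_k$ for all $k\in[h]$. Every edge increases the number of odd coordinates, so $F_h$ is acyclic.

### 2.1 Useful Properties of Fences

**Property 2.3.** *A phase map of $F_h$ whose clusters have at most $2c$ jobs takes at least $h+1$ values.*

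The proof is in Appendix A. The next property supplies many phase maps with only $h+1$ values.

**Property 2.4.** *Let $f_1,\dots,f_h:\{0,\dots,2c\}\to\{0,1\}$ be nondecreasing with respect to $\preceq$. Suppose that none of them is constant on any $L$ consecutive positions. Then $y\mapsto\sum_k f_k(y_k)$ is a phase map of $F_h$ whose clusters have at most $L^h$ jobs.*

*Proof.* Each summand is a phase map, so by Property 2.2 it is constant on a cluster. An edge changes $y_k$ by at most one. The values of $y_k$ within a cluster therefore form an interval on which $f_k$ is constant. This interval has fewer than $L$ positions. ∎

## 3 Hardness of $o(\log c/\log\log c)$-Factor Approximation

This section proves Theorem 1.1 by a reduction from hypergraph coloring.

### 3.1 Revisiting the Hypergraph Coloring Problem

An $r$-uniform hypergraph $G=(U,\mathcal E)$ has $r$-tuples of vertices as its hyperedges. The sets $U$ and $\mathcal E$ carry probability measures, which are used only in the analysis.

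- $G$ is ***balanced*** if some $\chi:U\to\{-1,+1\}$ satisfies $\left|\sum_{u\in e}\chi(u)\right|\le2$ for every hyperedge $e$.
- $G$ is ***$(\epsilon,\delta)$-dense*** if, for every vertex set of measure at least $\epsilon$, the hyperedges inside that set have measure at least $\delta$.

**Theorem 3.1** (Guruswami and Lee [13]). *For every even $r\ge4$ and every $\epsilon>0$, there are $\delta>0$ and a polynomial-time map from 3SAT formulas to $r$-uniform hypergraphs with the following property. Satisfiable formulas give balanced hypergraphs, and unsatisfiable formulas give $(\epsilon,\delta)$-dense hypergraphs.*

This is the two-color case of the main theorem of [13]. In its completeness case, each color appears at least $r/2-1$ times in every hyperedge. In its soundness case, $\delta=\epsilon^{O_r(1)}$. We use only that $\delta$ does not depend on the formula.

### 3.2 Modifying the Hypergraph Instance

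We proceed in two stages. The first passes to a product of hypergraphs. The second uses the product to label the jobs of a fence.

#### 3.2.1 Stage-1 Transformation: Creating a product instance

**Lemma 3.2.** *Fix an even $r\ge4$ and positive integers $N$ and $Q$. From a 3SAT formula we can compute in polynomial time $r$-uniform hypergraphs $G_i=(U_i,\mathcal E_i)$, for $i\in[N]$, such that the following hold.*

1. *If the formula is satisfiable, every $G_i$ is balanced.*
2. *Otherwise, for every $Q$-coloring of $U_1\times\dots\times U_N$, there are hyperedges $e_i\in\mathcal E_i$ such that $e_1\times\dots\times e_N$ is monochromatic.*

*Proof.* Put $\alpha_1=1/Q$. For $i=1,\dots,N$, apply Theorem 3.1 to the given formula with $\epsilon_i=\alpha_i/2$. This gives $G_i$ and $\delta_i$, and we put $\alpha_{i+1}=\epsilon_i\delta_i$. All these parameters are constants. The first claim is immediate.

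For the second claim, use product measures, and let $A_1$ be a color class of measure at least $\alpha_1$. We construct hyperedges $e_i$ and sets $A_i\subseteq U_i\times\dots\times U_N$ of measure at least $\alpha_i$ such that

$$e_1\times\dots\times e_{i-1}\times A_i\subseteq A_1 .$$

Given $A_i$, draw $z$ from $U_{i+1}\times\dots\times U_N$. The section $\{u:(u,z)\in A_i\}$ has expected measure at least $2\epsilon_i$. It therefore has measure at least $\epsilon_i$ with probability at least $\epsilon_i$. Since $G_i$ is $(\epsilon_i,\delta_i)$-dense, an independent random $e\in\mathcal E_i$ satisfies

$$\Pr_{e,z}\big[e\times\{z\}\subseteq A_i\big]\ge\epsilon_i\delta_i=\alpha_{i+1}.$$

Fix $e_i$ so that $A_{i+1}=\{z:e_i\times\{z\}\subseteq A_i\}$ has measure at least $\alpha_{i+1}$.

At the end, $A_{N+1}$ is a subset of positive measure of the one-point empty product. Hence $e_1\times\dots\times e_N\subseteq A_1$. ∎

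Density matters here, because a product of hypergraphs of large chromatic number can be 2-colorable [20].

#### 3.2.2 Stage-2 Transformation: Creating labeled fences

**Parameters.** Fix an integer $h\ge1$. Let $r$ be the smallest power of 2 with $r\ge(h+6)^2$, and let $\mathbb F$ be the field with $r$ elements. Apply Lemma 3.2 with

$$N=hr,\qquad Q=2^{\,h\cdot2^{hr}}.$$

Index the hypergraphs $G_{k,a}$ by the ***cells*** $(k,a)\in[h]\times\mathbb F$, where $k$ is the row and $a$ is the column. Index the $r$ vertices of each hyperedge $e$ as $e(b)$, for $b\in\mathbb F$.

**Tables.** A ***table*** places in each cell $(k,a)$ either a vertex of $G_{k,a}$ or a star $*$. For a table $X$ and a set $B$ of cells, $X^B$ is obtained by overwriting the cells of $B$ with stars. Write $X\sqsubseteq X'$ if $X'=X^B$ for some $B$.

**A tour of the polynomials.** View the $r^3$ polynomials of degree at most 2 over $\mathbb F$ as functions $\mathbb F\to\mathbb F$, and list them cyclically. Pass from each one to the next in $r$ steps, overwriting one value per step. This gives an infinite sequence of functions $\omega_0,\omega_1,\dots$ with period $r^4$ and two properties:

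- For each $j$, there is a column $a_j$ such that $\omega_j$ and $\omega_{j+1}$ agree outside $a_j$.
- Any $r^4$ consecutive terms include every polynomial of degree at most 2.

**Labels.** An ***array*** $\mathbf e$ is a choice of one hyperedge $e_{k,a}$ of $G_{k,a}$ for every cell. Fix an array $\mathbf e$ and a set $B$ of cells. For a job $y$ of $F_h$, put $j_k=\lfloor y_k/2\rfloor$. Define a star-free table $X(\mathbf e,y)$ and a set of cells $B[y]$ by

$$X(\mathbf e,y)_{k,a}=e_{k,a}\big(\omega_{j_k}(a)\big),\qquad B[y]=B\cup\{(k,a_{j_k}):y_k\text{ is odd}\}.$$

The ***label*** of $y$ is the table $X(\mathbf e,y)^{B[y]}$.

Row $k$ of the label depends on $y$ only through $y_k$. The row at position $2j+1$ is obtained from the row at position $2j$ by starring column $a_j$. It is obtained from the row at position $2j+2$ in the same way.

**Votes.** Suppose that every $G_{k,a}$ is balanced, with coloring $\chi_{k,a}$, and put $\chi_{k,a}(*)=+1$. The ***score*** of row $k$ of a table $X$ is $\sum_a\chi_{k,a}(X_{k,a})$. The ***vote*** of the row is 1 if its score is at least $-2$, and 0 otherwise. Adding stars never lowers a vote.

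**Lemma 3.3.** *Suppose that all the hypergraphs are balanced and that $B$ has at most $h$ cells in each row. For any array $\mathbf e$, let $f_k(y_k)$ be the vote of row $k$ in the label of $y$. Then $f_k$ is nondecreasing with respect to $\preceq$, and it is not constant on any $2r^4$ consecutive positions.*

*Proof.* Moving from an even position to an adjacent odd position only adds a star. This proves monotonicity.

Any $2r^4$ consecutive positions include $r^4$ consecutive even positions. So for every polynomial $P$ of degree at most 2, they include a position $2j$ with $\omega_j=P$. Let $s\le h$ be the number of cells of $B$ in row $k$. The score at such a position is $s+Y(P)$, where

$$Y(P)=\sum_{a:\,(k,a)\notin B}Y_a(P),\qquad Y_a(P)=\chi_{k,a}\big(e_{k,a}(P(a))\big).$$

It suffices to find one polynomial for each of the two votes.

Choose $P$ uniformly at random. The values $P(a)$ are uniform and 3-wise independent. Thus the signs $Y_a$ are 3-wise independent, and their means $\mu_a$ satisfy $|\mu_a|\le2/r$. In particular $|\mathbb E Y|\le2$. Some $P$ therefore has $Y(P)\ge-2$, and it gives the vote 1.

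For the vote 0, put $Z_a=\mu_a-Y_a$ and $Z=\sum_aZ_a=\mathbb EY-Y$. By pairwise independence,

$$\sigma^2:=\mathbb EZ^2=\sum_a(1-\mu_a^2)\ \ge\ r-h-1\ >\ (h+5)^2 .$$

By 3-wise independence and $|Z_a|\le2$, we have $\mathbb EZ^3=\sum_a\mathbb EZ_a^3\ge-2\sigma^2$. Let $M$ be the maximum value of $Z$. Then

$$0\le\mathbb E\big[(M-Z)(Z+\sigma)^2\big]=2M\sigma^2-2\sigma^3-\mathbb EZ^3\le2\sigma^2(M-\sigma+1).$$

Hence $M\ge\sigma-1>h+4$. A polynomial attaining $M$ has score

$$s+\mathbb EY-M<h+2-(h+4)=-2,$$

so it gives the vote 0. ∎

### 3.3 Gap Reduction from Hypergraph Coloring to Scheduling

Assume that $c\ge(2r^4)^h$. The DAG $D$ has unit jobs, arranged in rounds $0,\dots,h-1$. The number of machines is unlimited.

1. For each round $i$, each array $\mathbf e$, and each set $B$ with at most $i$ cells per row, create a separate copy $F(i,\mathbf e,B)$ of the fence $F_h$. Label its jobs using $\mathbf e$ and $B$.
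2. For each job $u$ of round $i$ and each job $v$ of round $i+1$, add the edge $(u,v)$ if $\mathrm{label}(u)\sqsubseteq\mathrm{label}(v)$.

**Size of the instance.** There are at most $h\,2^{hr}(2c+1)^h\prod_{k,a}|\mathcal E_{k,a}|$ jobs. For fixed $h$ and $c$, the construction takes polynomial time.

**Lemma 3.4.**

***Part 1:*** *If the formula is satisfiable, then $\mathrm{OPT}\le(4h-1)c$.*

***Part 2:*** *If the formula is unsatisfiable, then $\mathrm{OPT}>h^2c$.*

**Proof of Part 1 (balanced colorings → short schedule).** For a job $v$ of round $i$, put

$$\phi(v)=i+\big(\text{number of rows of $\mathrm{label}(v)$ with vote 1}\big).$$

The values lie in $\{0,\dots,2h-1\}$.

Along an edge between rounds, the round increases and no vote decreases. So $\phi$ strictly increases, and every cluster lies inside one fence. Inside a fence, Lemma 3.3 and Property 2.4 show that $\phi$ is a phase map whose clusters have at most $(2r^4)^h\le c$ jobs.

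Thus $\phi$ is a $(2h,c)$-phasing, and Property 2.1(b) gives the schedule. ∎

**Proof of Part 2 (dense hypergraphs → every schedule is long).** Suppose that $\mathrm{OPT}\le h^2c$. By Property 2.1(a), there is a phase map $\phi$ with values in $\{0,\dots,h^2-1\}$ whose clusters have at most $2c$ jobs. Call a job of round $i$ ***late*** if its phase is at least $(i+1)h$.

*Choosing the array.* Give each star-free table $X$ the color

$$\mathrm{col}(X)=\{(i,B):\text{some late job of round $i$ has label }X^B\}.$$

Here $i$ ranges over the $h$ rounds and $B$ over all $2^{hr}$ sets of cells, so there are at most $Q$ colors. By Lemma 3.2, there is an array $\mathbf e$ such that $\prod_{k,a}e_{k,a}$ is monochromatic. In particular, the tables $X(\mathbf e,y)$ have the same color for all $y$.

*A fence that starts late contains a late job.* Suppose that all jobs of a fence in round $i$ have phase at least $ih$. The restriction of $\phi$ to this fence is a phase map, and its clusters are contained in clusters of $\phi$. By Property 2.3, it takes at least $h+1$ values. So the fence contains a late job.

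*Induction over the rounds.* We claim that for each $i\in\{0,\dots,h-1\}$ there is a set $B_i$, with at most $i$ cells per row, such that every job of $F(i,\mathbf e,B_i)$ has phase at least $ih$.

For $i=0$, take $B_0=\emptyset$. Given $B_i$ with $i<h-1$, choose a late job $y$ of $F(i,\mathbf e,B_i)$, and put $B_{i+1}=B_i[y]$. This set has at most $i+1$ cells per row. The label of $y$ is $X(\mathbf e,y)^{B_{i+1}}$, so

$$(i,B_{i+1})\in\mathrm{col}\big(X(\mathbf e,y)\big).$$

Now let $y'$ be any job of $F(i+1,\mathbf e,B_{i+1})$. The table $X(\mathbf e,y')$ has the same color as $X(\mathbf e,y)$. Hence some late job $u$ of round $i$ satisfies

$$\mathrm{label}(u)=X(\mathbf e,y')^{B_{i+1}}\ \sqsubseteq\ X(\mathbf e,y')^{B_{i+1}[y']}=\mathrm{label}(y').$$

So $(u,y')$ is an edge, and $\phi(y')\ge\phi(u)\ge(i+1)h$. This proves the claim.

It follows that $F(h-1,\mathbf e,B_{h-1})$ contains a late job. Its phase is at least $h^2$, a contradiction. ∎

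**Proof of Theorem 1.1.** Put $h=\lceil\log c/(9\log\log c)\rceil$. Since $r<2(h+6)^2$,

$$\log\big((2r^4)^h\big)\le h\big(5+8\log(h+6)\big)=\left(\tfrac89+o(1)\right)\log c .$$

So $c\ge(2r^4)^h$ for all sufficiently large $c$. By Lemma 3.4, an $(h/4)$-approximation algorithm decides 3SAT. Finally, $h/4\ge\log c/(36\log\log c)$. ∎

**Corollary 3.5.** *Unless P = NP, scheduling unit jobs on unlimited machines with a uniform communication delay has no constant-factor approximation for the makespan. The same holds for the total completion time.*

*Proof.* The first claim follows from Theorem 1.1. For the second, add $n$ new unit jobs, each preceded by all $n$ jobs of $D$. In the satisfiable case, every job can finish by time $4hc+1$, so the total completion time is at most $10nhc$. In the unsatisfiable case, every new job finishes after time $h^2c$, so the total exceeds $nh^2c$. ∎

## 4 Algorithms with Improved Approximation Ratios

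This section proves Theorem 1.2. Job lengths and the number of machines are now arbitrary.

Put $K^*=\lceil\mathrm{OPT}/c\rceil$. By Property 2.1(a), there is a $(K^*,2c)$-phasing $\phi^*$, which we use only in the analysis. The following lemma, proved in Appendix A, reduces our task to finding a good phasing.

**Lemma 4.1.** *Given a $(K,4c)$-phasing, we can compute in polynomial time a schedule on $m$ machines of makespan $O(\mathrm{OPT}+Kc)$.*

### 4.1 Upper Bound as a Function of the Delay

**Lemma 4.2.** *An $(O(K^*\log^2c),\,2c)$-phasing can be computed in expected polynomial time. For fixed $c$, it can be computed in deterministic polynomial time.*

*Proof.* We count each job among its own ancestors and descendants.

**Step 1: Creating slabs.** In iteration $i=0,1,\dots$, simultaneously delete all jobs whose remaining ancestors have total weight at most $2c$. Let $\mathrm{front}(v)$ be the iteration that deletes $v$. When a job is deleted, so are its remaining ancestors. Hence $\mathrm{front}$ is a phase map.

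We show by induction that $\mathrm{front}\le\phi^*$. Suppose that all jobs remaining at iteration $i$ have $\phi^*\ge i$, and let $v$ be one of them with $\phi^*(v)=i$. Every path from a remaining ancestor to $v$ lies entirely in phase $i$ of $\phi^*$. These ancestors therefore belong to the cluster of $v$, and so $v$ is deleted.

Define $\mathrm{back}(v)$ in the same way using descendants. Then $-\mathrm{back}$ is a phase map, and $0\le\mathrm{back}<K^*$.

The ***slabs*** are the level sets of $\mathrm{front}-\mathrm{back}$. There are at most $2K^*$ of them. If two jobs of a slab are joined by a directed path, they have the same $\mathrm{front}$ and the same $\mathrm{back}$. Hence the ancestors of a job within its slab weigh at most $2c$, and so do its descendants within the slab.

**Step 2: Sampling ancestors.** Let $A(v)$ be the set of ancestors of $v$ in its slab. Weights are at least 1, so $1\le|A(v)|\le2c$. The ***class*** of $v$ is $j(v)=\lfloor\log|A(v)|\rfloor$. Put $\lambda=\lceil\ln(50c^2)\rceil$. For each class $j$, we find a set $R_j\subseteq V$ such that

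$$1\le|A(v)\cap R_j|\le5\lambda\qquad\text{for every job $v$ of class }j.\tag{1}$$

If $2^j\le\lambda$, take $R_j=V$. Otherwise, include each job independently with probability $\lambda/2^j$. For $v$ of class $j$, the count $\xi=|A(v)\cap R_j|$ has mean in $[\lambda,2\lambda]$. Thus

$$\Pr[\xi=0]\le e^{-\lambda},\qquad \Pr[\xi>5\lambda]\le e^{-5\lambda}\,\mathbb E e^{\xi}\le e^{2(e-1)\lambda-5\lambda}\le e^{-\lambda}.$$

Each job lies in at most $2c$ of the sets $A(\cdot)$. So $A(v)$ meets at most $4c^2$ of these sets, including itself. We have $e\cdot2e^{-\lambda}\cdot4c^2<1/2$, so the symmetric Lovász Local Lemma applies with constant slack. The algorithm of Moser and Tardos [19] finds $R_j$ in expected polynomial time. For fixed $c$ the dependency degree is bounded, and their deterministic algorithm applies.

**Step 3: Assigning phases.** Order the jobs lexicographically by the triple

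$$\big(\mathrm{front}(v)-\mathrm{back}(v),\ \ j(v),\ \ |A(v)\cap R_{j(v)}|\big),$$

and let each distinct triple be a phase. An edge $(u,v)$ inside a slab has $A(u)\subseteq A(v)$, so this is a phase map. By (1), it has $O(K^*\log^2c)$ values.

An edge $(u,v)$ inside a phase of class $j$ satisfies $A(u)\cap R_j=A(v)\cap R_j$. This set is therefore the same throughout a cluster, and it is nonempty by (1). Any member of it is a common ancestor of the cluster within the slab. So the cluster weighs at most $2c$. ∎

### 4.2 Upper Bound as a Function of the Number of Jobs

A semimetric has ***negative type*** if its distances are squared Euclidean distances. We use the following consequence of [2, 5, 16]. It is stated in [1, Theorem 3.1], together with the sampling procedure.

**Theorem 4.3.** *Given an $n$-point semimetric $d$ of negative type and $\Delta>0$, one can sample in polynomial time a set $Z$ of points with the following property. For every pair with $d(u,v)\ge\Delta$, with probability $\Omega(1)$ we have $u\in Z$ and $d(v,Z)=\Omega(\Delta/\sqrt{\log n})$.*

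**Lemma 4.4.** *An $(O(K^*\log^{3/2}n),\,4c)$-phasing can be computed in expected polynomial time.*

*Proof.* Use a unit vector $x_v$ and a real number $\tau_v$ for each job. Put

$$d(u,v)=1-\langle x_u,x_v\rangle=\tfrac12\|x_u-x_v\|^2.$$

Minimize $T$ subject to the following constraints:

- $d$ satisfies the triangle inequality, and $d\le1$;
- $\sum_u w_u\,(1-d(u,v))\le2c$ and $0\le\tau_v\le T$ for every job $v$;
- $\tau_v\ge\tau_u+d(u,v)$ for every edge $(u,v)$.

Giving orthonormal vectors to the clusters of $\phi^*$ and setting $\tau=\phi^*$ shows that the optimum is at most $K^*-1$. The program is strictly feasible: take inner products $1/(2n)$ between distinct jobs and widely spaced $\tau_v$. So we can compute a feasible solution with $T\le K^*$ in polynomial time. By the first two constraints, every set of diameter at most $1/2$ weighs at most $4c$.

Apply Theorem 4.3 with $\Delta=1/2$ to draw $J=O(\log n)$ sets $Z_1,\dots,Z_J$, discarding empty ones. For some $\eta=\Omega(1/\sqrt{\log n})$, the following holds with probability at least $1/2$: every pair with $d(u,v)\ge1/2$ has an index $j$ with

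$$|d(u,Z_j)-d(v,Z_j)|\ge\eta.\tag{2}$$

Repeat the sampling until it does.

Put $g_0(v)=\tau_v$ and $g_j(v)=\tau_v+d(v,Z_j)$. No $g_j$ decreases along an edge $(u,v)$, because

$$|d(u,Z_j)-d(v,Z_j)|\le d(u,v)\le\tau_v-\tau_u.$$

Hence $\phi=\sum_{j=0}^J\lfloor2g_j/\eta\rfloor$ is a phase map. It has $O(J(T+1)/\eta)=O(K^*\log^{3/2}n)$ values.

By Property 2.2, each $g_j$ varies by less than $\eta/2$ on a cluster. So each $d(\cdot,Z_j)=g_j-g_0$ varies by less than $\eta$. By (2), the cluster has diameter less than $1/2$, and it weighs at most $4c$. ∎

**Proof of Theorem 1.2.** Convert the phasings of Lemmas 4.2 and 4.4 into schedules using Lemma 4.1. Form a third schedule by list scheduling the connected components of $D$, each treated as one indivisible job. Output the best of the three.

If $\mathrm{OPT}\le c$, no edge crosses machines in an optimal schedule. The third schedule then has makespan at most $2\,\mathrm{OPT}$.

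If $\mathrm{OPT}>c$, then $K^*c\le2\,\mathrm{OPT}$. The first two schedules then have makespans $O(\log^2c)\cdot\mathrm{OPT}$ and $O(\log^{3/2}n)\cdot\mathrm{OPT}$. For the deterministic claim, omit the second schedule. ∎

## 5 Conclusions and Open Problems

A uniform communication delay rules out constant-factor approximation, even when jobs have unit length and machines are unlimited. Unless P = NP, the best ratio for a fixed delay lies between $\Omega(\log c/\log\log c)$ and $O(\log^2c)$. We do not know the correct exponent.

Our lower bound is in terms of $c$. The size of the reduction grows too quickly with $c$ to give a bound of the form $(\log n)^{\Omega(1)}$, which is known for resource scheduling [6] and for non-uniform delays [7, 14]. Proving such a bound is a second open problem.

## A Appendix

**Proof of Property 2.3.** Suppose that the phase map takes at most $h$ values, and name them by distinct colors from $[h]$. An edge changes each coordinate by at most one, and a cluster has at most $2c$ jobs. So no cluster meets both faces $y_k=0$ and $y_k=2c$.

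Let $\mathbf u_1,\dots,\mathbf u_h$ be the standard unit vectors. For a job $y$ of color $k$, put

$$g(y)=\begin{cases}-\mathbf u_k&\text{if the cluster of $y$ contains a job whose $k$-th coordinate is }0,\\+\mathbf u_k&\text{otherwise.}\end{cases}$$

The function $g$ is constant on clusters. For every $k$, we have $g(y)_k\le0$ when $y_k=0$, and $g(y)_k\ge0$ when $y_k=2c$.

We extend $g$ to the solid cube. For $x\in[0,2c]^h$ and $\theta\in(0,1)$, define a job $y(x,\theta)$ coordinate by coordinate. If $x_k$ is within distance $\theta$ of an even integer, round it to that integer. Otherwise, round it to the nearest odd integer. Put

$$\bar g(x)=\int_0^1g\big(y(x,\theta)\big)\,d\theta .$$

If $x$ and $x'$ lie in a common unit cube of the grid, their roundings differ only on a set of $\theta$ of measure at most $\|x-x'\|_1$. So $\bar g$ is continuous. It satisfies $\bar g_k\le0$ on the face $x_k=0$ and $\bar g_k\ge0$ on the face $x_k=2c$. The Poincaré–Miranda theorem states that a continuous map from a cube to $\mathbb R^h$ with these sign conditions has a zero. Let $x$ be a zero of $\bar g$.

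An average of signed standard unit vectors can vanish only if two of them are opposite. So two of the jobs $y(x,\theta)$ have values $\mathbf u_k$ and $-\mathbf u_k$ for some $k$, and both have color $k$.

As $\theta$ decreases, each coordinate of $y(x,\theta)$ changes at most once, from an even integer to an adjacent odd one. The two jobs are therefore joined by an edge, and so they lie in the same cluster. This contradicts the fact that $g$ is constant on clusters. ∎

**Proof of Lemma 4.1.** Let $\phi$ be the given phasing. Let $\ell(v)\le\mathrm{OPT}$ be the maximum total length of a path ending at $v$, including $v$. Define

$$\psi(v)=\phi(v)+\left\lfloor\frac{\ell(v)-t_v}{c}\right\rfloor+\left\lfloor\frac{\ell(v)}c\right\rfloor .$$

Its values lie between $0$ and $K+2\,\mathrm{OPT}/c$. Every edge $(u,v)$ has $\ell(v)\ge\ell(u)+t_v$. So all three terms are phase maps, and

$$\psi(v)-\psi(u)\ge\lfloor t_u/c\rfloor+\lfloor t_v/c\rfloor.\tag{3}$$

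By (3), a job of length at least $c$ forms a cluster of $\psi$ by itself. Every other cluster of $\psi$ consists of shorter jobs and lies in a cluster of $\phi$. Its total length is therefore at most $4c$.

Contract each cluster $C$ of $\psi$ into one job of length $t(C)=\sum_{v\in C}t_v$. The result is a DAG, because $\psi$ strictly increases along its edges. Every edge $(C,C')$ satisfies

$$t(C)+c\le5c\,\big(\psi(C')-\psi(C)\big).$$

This is immediate if $t(C)\le4c$, and it follows from (3) if $C$ is a single long job. Summing along any path of clusters, and bounding its last cluster separately, gives

$$\sum_{C\text{ on the path}}\big(t(C)+c\big)\le5c\left(K+\frac{2\,\mathrm{OPT}}c\right)+(\mathrm{OPT}+5c)=O(\mathrm{OPT}+Kc).\tag{4}$$

Now run list scheduling on the contracted DAG. A cluster becomes available $c$ time units after its last predecessor finishes, or at time 0 if it has none. Each cluster runs on one machine in topological order. The resulting schedule is feasible.

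Following Graham [12], start from the cluster that finishes last, and repeatedly pass to the predecessor that finishes last. This traces a path. At every moment, either all machines are busy, or a cluster of the path is running, or a cluster of the path finished at most $c$ time units ago. Moments of the first kind total at most $\sum_vt_v/m\le\mathrm{OPT}$. The others are bounded by (4). ∎

## References

[1] S. Arora, J. R. Lee, A. Naor. Euclidean distortion and the sparsest cut. *J. Amer. Math. Soc.*, 2008. arXiv:math/0508154.

[2] S. Arora, S. Rao, U. Vazirani. Expander flows, geometric embeddings and graph partitioning. *J. ACM*, 2009.

[3] J. Augustine, S. Banerjee, S. Irani. Strip packing with precedence constraints and strip packing with release times. *SPAA*, 2006.

[4] N. Bansal. Scheduling open problems: old and new. Survey talk, *MAPSP*, 2017.

[5] S. Chawla, A. Gupta, H. Räcke. Embeddings of negative-type metrics and an improved approximation to generalized sparsest cut. *ACM Trans. Algorithms*, 2008.

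[6] R. Das, H. Sun. Almost tight approximation hardness and online algorithms for resource scheduling. arXiv:2509.01086, 2025.

[7] S. Davies, J. Kulkarni, T. Rothvoss, S. Sandeep, J. Tarnawski, Y. Zhang. On the hardness of scheduling with non-uniform communication delays. *SODA*, 2022.

[8] S. Davies, J. Kulkarni, T. Rothvoss, J. Tarnawski, Y. Zhang. Scheduling with communication delays via LP hierarchies and clustering. *FOCS*, 2020.

[9] P. Erdős. On extremal problems of graphs and generalized graphs. *Israel J. Math.*, 1964.

[10] D. Gale. The game of Hex and the Brouwer fixed-point theorem. *Amer. Math. Monthly*, 1979.

[11] R. Giroudeau, J.-C. König, F. K. Moulai, J. Palaysi. Complexity and approximation for precedence constrained scheduling problems with large communication delays. *Theoret. Comput. Sci.*, 2008.

[12] R. L. Graham. Bounds for certain multiprocessing anomalies. *Bell System Tech. J.*, 1966.

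[13] V. Guruswami, E. Lee. Strong inapproximability results on balanced rainbow-colorable hypergraphs. *Combinatorica*, 2018.

[14] V. Guruswami, X. Ren, S. Tang. Inapproximability of unique-machine precedence scheduling for unit-length jobs. arXiv:2607.26590, 2026.

[15] J. A. Hoogeveen, J. K. Lenstra, B. Veltman. Three, four, five, six, or the complexity of scheduling with communication delays. *Oper. Res. Lett.*, 1994.

[16] J. R. Lee. On distance scales, embeddings, and efficient relaxations of the cut cone. *SODA*, 2005.

[17] R. Lepère, C. Rapine. An asymptotic $O(\ln\rho/\ln\ln\rho)$-approximation algorithm for the scheduling problem with duplication on large communication delay graphs. *STACS*, 2002.

[18] B. Maiti, R. Rajaraman, D. Stalfa, Z. Svitkina, A. Vijayaraghavan. Scheduling precedence-constrained jobs on related machines with communication delay. *FOCS*, 2020.

[19] R. A. Moser, G. Tardos. A constructive proof of the general Lovász Local Lemma. *J. ACM*, 2010.

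[20] D. Mubayi, V. Rödl. On the chromatic number and independence number of hypergraph products. *J. Combin. Theory Ser. B*, 2007.

[21] C. H. Papadimitriou, M. Yannakakis. Towards an architecture-independent analysis of parallel algorithms. *SIAM J. Comput.*, 1990.

[22] V. J. Rayward-Smith. UET scheduling with unit interprocessor communication delays. *Discrete Appl. Math.*, 1987.

[23] P. Schuurman, G. J. Woeginger. Polynomial time approximation algorithms for machine scheduling: ten open problems. *J. Scheduling*, 1999.

[24] O. Svensson. Conditional hardness of precedence constrained scheduling on identical machines. *STOC*, 2010.
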